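\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{mnthm}{Theorem}
\renewcommand\themnthm{\Alph{mnthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newcommand\rmrk[1]{\smallskip\par\emph{#1. }}
\newcommand\A{\mathbb A}\newcommand\CC{\mathbb C}\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}\newcommand\ZZ{\mathbb Z}
\newcommand\SL{\mathrm{SL}}\newcommand\GL{\mathrm{GL}}
\newcommand\SU{\mathrm{SU}}\newcommand\SO{\mathrm{SO}}\newcommand\U{\mathrm U}
\newcommand\F{\mathbf F}\newcommand\Eis{\mathrm{Eis}}
\newcommand\re{\mathrm{Re}\,}\newcommand\Tr{\mathrm{Tr}\,}
\newcommand\diag{\mathrm{diag}}\newcommand\Hom{\mathrm{Hom}}
\newcommand\vol{\mathrm{vol}}
\newcommand\X{\mathcal X}\newcommand\K{\mathcal K}\newcommand\M{\mathcal M}
\newcommand\pp{\mathfrak p}\newcommand\ph{\varphi}

\begin{document}

\title[Non-vanishing of non-abelian Fourier terms]
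{Non-vanishing of the non-abelian Fourier terms of generic cusp forms on SU(2,1)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fourier expansion of a cusp form on $\SU(2,1)$ has an abelian part, and one non-abelian part for each non-zero frequency on the center of the Heisenberg group. For the Picard modular group we show that if the part of a single non-zero frequency vanishes, then the whole abelian part vanishes. So the analogue of Lehmer's conjecture holds for generic cusp forms, and such a form is determined by any one of its Fourier--Jacobi coefficients. For arbitrary level we show that a Fourier--Jacobi coefficient of a generic form can vanish only for a local reason. As a consequence, conjugate self-dual cuspidal representations of $\GL_3$ over an imaginary quadratic field have non-zero central $L$-value for infinitely many anticyclotomic twists of fixed conductor. No condition at the infinite place is needed, so Maass forms are included.
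\end{abstract}
\maketitle

\section{Introduction}

Automorphic forms on $\SU(2,1)$ have Fourier terms of two kinds. The abelian terms belong to characters of the Heisenberg group $N$, and the non-abelian terms to its Stone--von Neumann representations. Bruggeman and Miatello \cite{BM1} determine the modules in which these terms lie. That tells which terms the real place \emph{allows} for a given cusp form. In \cite{BM2} they show that the Poincar\'e series of all orders, abelian and non-abelian, together detect all cusp forms.

Here we ask which of the allowed terms actually \emph{occur}. For $\SL_2(\ZZ)$ this is Lehmer's problem, which is open even for the discriminant function. We answer it on $\SU(2,1)$ for generic cusp forms, with the non-abelian terms grouped according to their central character.

The non-abelian coefficients of a Hecke eigenform are periods, and a non-zero period gives a non-zero central value of a twisted standard $L$-function. These periods were studied by Gelbart and Rogawski \cite{GR}. Since a cusp form has at least one non-zero non-abelian term, one obtains some twist with non-zero central value; see Jiang and Zhang \cite{JZ}, who treat unitary groups in at most four variables. That argument does not control the conductor of the twist.

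For Hecke $L$-functions, Greenberg \cite{Gr} proved non-vanishing for twists of fixed conductor and growing infinity type. In higher rank there are $p$-adic methods, for instance in \cite{Ei}, which need a cohomological component at infinity. Michel, Ramakrishnan and Yang \cite{MRY} obtain non-vanishing results in which the representation of $\U(2,1)$ varies. For a fixed representation of $\GL_3$, the twists of infinity type up to $Y$ form a family of size about $Y$ with analytic conductor up to about $Y^6$. These are the proportions of the sixth moment of the Riemann zeta function. We will not use moments.

Our method is to restrict a cusp form to a modular curve through the cusp. By Gelbart and Piatetski-Shapiro \cite{GPS}, the continuous spectrum of the restriction is governed by the abelian terms. On the other hand, the Fourier coefficients of the restriction are values of the non-abelian terms. If one of them vanishes as a function on the group, then its discrete and continuous parts vanish separately, since the Casimir operator tells them apart. The continuous part can be computed.

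\subsection{Overview of the main results}
Let $E$ be an imaginary quadratic field with ring of integers $\mathcal O$, and fix $\delta\in E^\times$ with $\bar\delta=-\delta$. Let $G$ be the unitary group over $\QQ$ of the hermitian matrix
\[ \begin{pmatrix}0&0&\delta\\0&1&0\\-\delta&0&0\end{pmatrix}, \]
so that $\SU(2,1)=G(\RR)\cap \SL_3(\CC)$. We embed $H=\SL_2$ in $G$ by letting it act on the first and third coordinates. We put
\[ n(b,x)=\begin{pmatrix}1&b&x-\tfrac12\delta b\bar b\\0&1&-\delta\bar b\\0&0&1\end{pmatrix},
\qquad w=\begin{pmatrix}0&0&-1\\0&1&0\\1&0&0\end{pmatrix},\]
\[ z(x)=n(0,x),\qquad t(y)=\diag(y,1,\bar y^{-1}),\qquad m(u)=\diag(1,u,1)\quad(u\bar u=1). \]
The $n(b,x)$ form the group $N$, and the $z(x)$ form its center $Z$, which is also the upper unipotent subgroup of $H$. The $m(u)$ form a group $M$. The group $Z$ is central in $R=NM$.

\rmrk{The Picard modular group}
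Let $\Gamma=\SU(2,1)\cap\SL_3(\mathcal O)$. For a cusp form $f$ on $\Gamma\backslash \SU(2,1)$ and $\ell\in\ZZ$ we have the Fourier--Jacobi coefficient
\[ \F_\ell f(g)=\int_0^1 f\bigl(z(x)g\bigr)\,e^{-2\pi i\ell x}\,dx . \]
The function $\F_0f$ is the sum of the abelian Fourier terms. For $\ell\ne0$, the function $\F_\ell f$ is the sum of the non-abelian terms with one central character. In the notation of \cite{BM1} it is a sum over the shift parameter $c$ and the metaplectic parameter $d$.

\begin{mnthm}\label{thA}
Let $f$ be a cusp form for $\Gamma$, of any $K$-type. If $\F_\ell f=0$ for one integer $\ell\neq0$, then $\F_0f=0$.
\end{mnthm}

So a form with a non-zero abelian term has $\F_\ell f\neq0$ for every $\ell$. Moreover, each $\F_\ell$ is injective on the orthogonal complement of the cusp forms with $\F_0f=0$. In dual form: the Poincar\'e series with one given non-trivial central character detect every cusp form that is detected by the abelian Poincar\'e series at the same cusp.

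\rmrk{Arbitrary level}
Let $\A=\RR\times\A_f$ be the ring of adeles of $\QQ$, and $\psi$ the character of $\A/\QQ$ with $\psi_\infty(x)=e^{2\pi ix}$. We write $[G]=G(\QQ)\backslash G(\A)$, and similarly for other groups. For $\ell\in\QQ$ and a function $\ph$ on $[G]$ or $[H]$ we put
\[ \F_\ell\ph(g)=\int_{\A/\QQ}\ph\bigl(z(x)g\bigr)\,\psi(-\ell x)\,dx. \]
Let $\psi_N(n(b,x))=\psi(\Tr b)$. An irreducible unitary cuspidal representation $\pi=\pi_\infty\otimes\pi_f$, taken on its smooth vectors, is \emph{generic} if the Whittaker function $W_\ph(g)=\int_{[N]}\ph(ng)\overline{\psi_N(n)}\,dn$ is non-zero for some $\ph\in\pi$.

At the cost of raising the level, one can remove from a form all terms with $\ell$ in a given arithmetic progression. For generic forms this is the only way in which a coefficient can vanish.

\begin{mnthm}\label{thB}
Let $\pi$ be generic, let $\ph=v_\infty\otimes v\in\pi$ be non-zero, and let $\ell\in\QQ^\times$. The following statements are equivalent.
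\begin{enumerate}
\item[i)] $\F_\ell\ph$ vanishes on $R(\A)G(\RR)$.
\item[ii)] There is an integer $q\ge1$ such that $\F_{\ell'}\ph$ vanishes on $R(\A)G(\RR)$ for all $\ell'\in\ell+q\ZZ$.
\item[iii)] $\int_L\psi(-\ell x)\,\pi_f(z(x))v\,dx=0$ for some compact open subgroup $L\subset\A_f$.
\end{enumerate}
\end{mnthm}

\rmrk{Central values}
Let $\Pi$ be a conjugate symplectic cuspidal representation of $\GL_3(\A_E)$. This means that the Galois conjugate of $\Pi$ is its contragredient, and that its central character restricts on $\A^\times$ to the quadratic character $\eta$ of $E/\QQ$. We also allow isobaric sums of distinct conjugate symplectic cuspidal representations, of total rank three. A Hecke character of $E$ is \emph{anticyclotomic} if it is trivial on $\A^\times$. We consider the following condition.
\begin{enumerate}
\item[$(\ast)$] For each prime $p$ not split in $E$ there is a non-trivial character $\psi'$ of $E_p/\QQ_p$ such that $\varepsilon(\frac12,\sigma,\psi')=1$ for all irreducible conjugate symplectic summands $\sigma$ of the Langlands parameter of $\Pi_p$.
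\end{enumerate}
Scaling $\psi'$ by a non-norm multiplies $\varepsilon(\frac12,\sigma,\psi')$ by $(-1)^{\dim\sigma}$. So the condition at $p$ holds whenever there is only one such summand up to isomorphism, since its dimension is then odd. This is the case if $\Pi_p$ is square integrable, or if $p$ is inert and $\Pi_p$ is unramified.

\begin{mnthm}\label{thC}
Let $\Pi$ be as above, with arbitrary component at infinity.
\begin{enumerate}
\item[i)] If $\Pi$ satisfies $(\ast)$, then $L(\frac12,\Pi\otimes\lambda)\ne0$ for infinitely many anticyclotomic Hecke characters $\lambda$ that are unramified at all primes.
\item[ii)] In all cases there is an anticyclotomic character $\lambda_0$ such that the conclusion of i) holds for $\Pi\otimes\lambda_0$.
\end{enumerate}
\end{mnthm}

\rmrk{Example}
Let $f$ be a Hecke--Maass cusp form for $\SL_2(\ZZ)$ with non-zero Hecke eigenvalue at $2$. Let $\rho$ be the unitary Hecke character of $E=\QQ(i)$ attached to the curve $y^2=x^3-x$. For even $k\ge2$ let $\theta_k$ be the newform of weight $k$ and level $32$ attached to $\rho^{k-1}$. The base change of $\mathrm{Sym}^2f$, twisted by $\rho$, satisfies $(\ast)$: at $2$ its only conjugate symplectic summand is $\rho_2$. Hence $L(\frac12,\mathrm{Sym}^2f\times\theta_k)\neq0$ for infinitely many $k$.

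\rmrk{Limitations}
Theorems \ref{thA} and \ref{thB} say nothing about cusp forms without abelian terms, such as the holomorphic ones. Theorem \ref{thC} gives no lower bound for the density of the characters $\lambda$.

\smallskip
Theorem \ref{thA} is proved in Section \ref{s-sl2}. Section \ref{s-loc} has the local results for Theorem \ref{thB}, whose proof is completed in Section \ref{s-glob}. In Section \ref{s-cv} we deduce Theorem \ref{thC}, with use of known cases of the Gan--Gross--Prasad conjectures.

\section{Fourier terms on SL(2)}\label{s-sl2}

We show that the vanishing of a Fourier term of a function on $[H]$ is inherited by each Eisenstein series in its spectral expansion. For the spectral theory we refer to \cite{Bo}.

\subsection{Eisenstein series}
Let $K_H=\SO(2)\,\SL_2(\hat\ZZ)$. By $I(s)$ we denote the space of $K_H$-finite functions $f$ on $Z(\A)\,t(\QQ^\times)\backslash H(\A)$ with $f(t(a)h)=a^{1+s}f(h)$ for $a\in\RR_{>0}$. It is the direct sum, over the characters $\omega$ of $\A^\times/\QQ^\times\RR_{>0}$, of the subspaces $I(\omega,s)$ given by
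\[ f(t(a)h)=\omega(a)\,|a|^{1+s}f(h)\qquad(a\in\A^\times). \]
The Eisenstein series $\Eis(f)$ of $f\in I(s)$ converges for $\re s>1$. By meromorphic continuation it is defined for $s$ outside a discrete set.

Let $\ell\in\QQ^\times$, and let $S$ be a finite set of primes outside which $\ell$ is a unit. Suppose that $f=f_\infty\otimes f_S\otimes f^S\in I(\omega,s)$, with $f^S$ spherical. For $h\in H(\RR)$ we have the usual formula
\begin{equation}\label{FE}
\F_\ell\Eis(f)(h)=J_\infty f_\infty(h)\cdot J_Sf_S\cdot\frac{f^S(1)}{L^S(1+s,\omega)} .
\end{equation}
Here
\[ J_Sf_S=\int_Lf_S(wz(x))\,\psi(-\ell x)\,dx \]
for any sufficiently large compact open subgroup $L$ of $\QQ_S=\prod_{p\in S}\QQ_p$, and $J_\infty f_\infty(h)$ is the analytic continuation of $\int_\RR f_\infty(wz(x)h)e^{-2\pi i\ell x}\,dx$.

If $f_\infty$ has weight $k$ under $\SO(2)$ and $f_\infty(1)=1$, then $J_\infty f_\infty(t(a))$ is a non-zero multiple of $W_{\pm k/2,s/2}(4\pi|\ell|a^2)/\Gamma\bigl(\frac{1+s\pm k}2\bigr)$. Hence
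\begin{equation}\label{Jinf}
J_\infty f_\infty\neq0\quad\text{if $f_\infty\neq0$ has a weight and $s\notin\ZZ$.}
\end{equation}

\subsection{The continuous part}
Let $\Phi$ be a smooth, rapidly decreasing function on $[H]$ that has weight $k$ and is right invariant under a compact open subgroup $U\subset H(\A_f)$. For $\re s>1$ we put
\begin{equation}\label{Phis}
\Phi_s(h)=\int_0^\infty\F_0\Phi\bigl(t(a)h\bigr)\,a^{s-1}\,\frac{da}a .
\end{equation}
This is an element of $I(-s)$.

\begin{prop}\label{p-sl2}
Let $\ell\in\QQ^\times$. If $\F_\ell\Phi$ vanishes on $H(\RR)$, then so does $\F_\ell\Eis(\Phi_s)$, for all $s$ with $\re s>1$ outside a discrete set.
\end{prop}

\begin{proof}
Unfolding gives $\int_{[H]}\Phi\,\Eis(f)=c\int_{K_H}\Phi_s\,f$ for $f\in I(s)$, with a constant $c>0$. The restriction of $\Phi_s$ to $K_H$ lies in the finite-dimensional space determined by $k$ and $U$. So $\Phi_s$ continues meromorphically to $\CC$, without poles on $i\RR$. For $s\in i\RR$ we get
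\[ c\,\Eis(\Phi_s)=\sum_e\bigl\langle\Phi,\Eis(e)\bigr\rangle\,\Eis(e), \]
where $e$ runs over an orthonormal basis of the $U$-fixed vectors of weight $k$ in $I(-s)$. By the functional equation and the unitarity of the intertwining operator, this is an even function of $s$.

Let $\mathcal V\subset L^2([H]/U)$ consist of the functions $\Psi$ for which $\F_\ell\Psi$ vanishes almost everywhere on $H(\RR)$. If $z(q\hat\ZZ)\subset U$ and $q\ell\in\ZZ$, then
\[ \F_\ell\Psi(h)=\frac1q\int_0^q\Psi(z(x)h)\,e^{-2\pi i\ell x}\,dx\qquad(h\in H(\RR)). \]
So $\F_\ell$ is continuous with values in $L^2_{\mathrm{loc}}(H(\RR))$, and $\mathcal V$ is closed. It is also invariant under right translation by $H(\RR)$. Therefore the spectral projections of the Casimir operator preserve $\mathcal V$.

For $Y>0$, take the set of Casimir eigenvalues of the representations $I(ir)$ with $|r|\le Y$. Remove from it the countably many eigenvalues of the Casimir operator in $L^2([H]/U)$. The spectral projection for the remaining set sends $\Phi$ to a fixed non-zero multiple of $\int_0^Y\Eis(\Phi_{ir})\,dr$. Since $\Phi\in\mathcal V$, we get
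\[ \int_0^Y\F_\ell\Eis(\Phi_{ir})(h)\,dr=0\qquad(h\in H(\RR),\ Y>0). \]
Differentiation in $Y$ gives the vanishing for $s\in i\RR$, and meromorphic continuation gives the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
Fix $g\in\SU(2,1)$. Since $\SL_2(\ZZ)\subset\Gamma$, the function $h\mapsto f(hg)$ lives on $\SL_2(\ZZ)\backslash\SL_2(\RR)=[H]/\SL_2(\hat\ZZ)$. It decreases rapidly, because $f$ is a cusp form. Let $\Phi$ be its component of some weight $k$, which we may assume to be even. Then $\F_\ell\Phi=0$ on $H(\RR)$.

We have $\Phi_s=\Phi_s(1)\,e$, where $e\in I(1,-s)$ is the $\SL_2(\hat\ZZ)$-fixed vector of weight $k$ with $e(1)=1$. Formula \eqref{FE} takes the classical form
\[ \F_\ell\Eis(e)=\frac{\sum_{d\mid\ell,\,d>0}d^s}{\zeta(1-s)}\;J_\infty e_\infty , \]
which is non-zero for $s$ outside a discrete set. By Proposition \ref{p-sl2}, $\Phi_s(1)=0$ for $\re s>1$. Mellin inversion gives $\F_0\Phi(1)=0$. Summing over $k$ we obtain $\F_0f(g)=0$.
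\end{proof}

\rmrk{Remark}
The same proof applies to $\SU(n,1)$ for all $n\ge2$, with the middle entry of the hermitian matrix replaced by a positive definite block.

For higher level several Eisenstein series contribute, and they might cancel each other. Also the factors $J_Sf_S$ might vanish. The next two sections deal with these two possibilities, the second one first.

\section{Twisted Jacquet modules}\label{s-loc}

In this section $p$ is a prime, $E_p=E\otimes\QQ_p$, and $G$, $N$, $M$ denote the groups of $\QQ_p$-points. We fix $\ell\in\QQ_p^\times$ and an irreducible unitary generic representation $\pi_p$ of $G$, with Whittaker model $v\mapsto W_v$. We show that the values of $W_v$ on the big Bruhat cell detect the central frequency $\ell$.

Let $\pi_p^\ell$ be the quotient of $\pi_p$ by the span of the vectors $\pi_p(z(x))v-\psi(\ell x)v$. For compact open subgroups $L\subset\QQ_p$ we put
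\[ Q_Lv=\int_L\psi(-\ell x)\,\pi_p(z(x))v\,dx . \]
The operator $\vol(L)^{-1}Q_L$ is an orthogonal projection. A vector $v$ has image zero in $\pi_p^\ell$ if and only if $Q_Lv=0$ for some $L$, and then this holds for all larger $L$. The following lemma is a standard stability argument; compare \cite{CS} and \cite{LM}.

\begin{lem}\label{l-st}
For each $v\in\pi_p$, the number $\langle Q_Lv,v\rangle$ and the function
\[ T_pv(y)=W_{Q_Lv}\bigl(t(y)w\bigr)\qquad(y\in E_p^\times) \]
are independent of $L$, for $L$ sufficiently large.
\end{lem}

\begin{proof}
Let $c$ be a function on $\QQ_p$ such that $c(ux)=c(x)$ for $|x|\geq C$ and $u\in1+p^e\ZZ_p$. Then $\int_{|x|=p^j}c(x)\psi(-\ell x)\,dx=0$ for all $j$ beyond a bound that depends only on $C$, $e$ and $\ell$.

The vector $v$ is fixed by $t(u)$ for $u\in\ZZ_p^\times$ near $1$, and $t(u)z(x)t(u)^{-1}=z(u^2x)$. So $c(x)=\langle\pi_p(z(x))v,v\rangle$ has the property above. In $\SL_2$ we have
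\[ wz(x)=z(-1/x)\,t(1/x)\begin{pmatrix}1&0\\1/x&1\end{pmatrix}. \]
Since $\psi_N$ is trivial on $Z$, this gives
\begin{equation}\label{big}
W_v\bigl(t(y)wz(x)\bigr)=W_v\bigl(t(y/x)\bigr)
\end{equation}
for $|x|\ge C$, with $C$ independent of $y$. So this function of $x$ has the property as well, uniformly in $y$.
\end{proof}

The function $T_pv$ depends only on the image of $v$ in $\pi_p^\ell$.

\begin{prop}\label{p-loc}
If $T_p(\pi_p(n)v)=0$ for all $n\in N$, then $v$ has image zero in $\pi_p^\ell$.
\end{prop}

\begin{proof}
The upper triangular subgroup $B$ is the product of $N$, $t(E_p^\times)$ and the center of $G$. The operators $Q_L$ commute with $N$, and a compact subset of $N$ moves $v$ to only finitely many vectors. So the hypothesis and Lemma \ref{l-st} give:
\begin{equation}\label{van}
\text{on each compact subset of $BwN$, $\ W_{Q_Lv}=0$ for $L$ large.}
\end{equation}

Let $\mathcal C$ be the space of smooth functions $\phi$ on $G$ that have compact support modulo $N$ and satisfy $\phi(ng)=\psi_N(n)\phi(g)$. By admissibility, the formula
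\[ \langle u,j(\phi)\rangle=\int_{N\backslash G}W_u(g)\,\overline{\phi(g)}\,dg\qquad(u\in\pi_p) \]
defines an intertwining operator $j:\mathcal C\to\pi_p$. It is non-zero, hence surjective. We write $v=j(\phi)$. Since $\|Q_Lv\|^2=\vol(L)\langle Q_Lv,v\rangle$, it suffices to show that $\langle Q_Lv,v\rangle=0$ for $L$ large.

\rmrk{Non-split case}
Here $G=B\sqcup BwN$. Take $L_1$ on which $x\mapsto \psi(\ell x)$ is non-trivial, and put $\phi_1=\vol(L_1)^{-1}Q_{L_1}\phi$. For $b\in B$ we have $\phi(bz(x))=\phi(b)$, because $B$ normalizes $Z$. So $\phi_1$ vanishes on $B$, and its support modulo $N$ is a compact subset of the big cell. For large $L\supset L_1$, statement \eqref{van} gives
\[ \langle Q_Lv,v\rangle=\langle Q_Lv,j(\phi_1)\rangle=\int_{N\backslash G}W_{Q_Lv}\,\overline{\phi_1}=0 . \]

\rmrk{Split case}
Here $G=\GL_3(\QQ_p)$. Let $K_p=\GL_3(\ZZ_p)$, and put
\[ \Theta\bigl(n\,\diag(a_1,a_2,a_3)\,k\bigr)=|a_1/a_3|\qquad(n\in N,\ k\in K_p). \]
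The representation $\pi_p$ is tempered, or induced from $|\cdot|^r\chi\times\chi'\times|\cdot|^{-r}\chi$ with unitary $\chi,\chi'$ and $0<r<\frac12$; see \cite{JS}. The function $W_v$ vanishes unless $|a_1/a_2|$ and $|a_2/a_3|$ are bounded, and its asymptotic expansion \cite[\S2]{JPSS} gives $|W_v|\ll\Theta^\nu$ for some $\nu$ with $\frac12<\nu<1$.

The integral $\Xi(g)=\int_{K_p}\Theta(kg)\,dk$ is Harish-Chandra's function. It satisfies $\Xi(z(x))\ll(1+|x|)^{-2+\epsilon}$ for each $\epsilon>0$; see \cite[II.1]{Wa}. H\"older's inequality gives
\[ \int_{N\backslash G}\bigl|\phi(g)\,W_v(gz(x))\bigr|\,dg\;\ll\;\int_{K_p}\Theta(kz(x))^\nu\,dk\;\le\;\Xi(z(x))^\nu . \]
This is integrable over $x\in\QQ_p$, since $2\nu>1$. The big cell has full measure. By \eqref{van} and dominated convergence, $\langle Q_Lv,v\rangle=\int W_{Q_Lv}\,\bar\phi$ tends to $0$ as $L$ increases. By Lemma \ref{l-st} it is zero for $L$ large.
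\end{proof}

We call $p$ \emph{good} if it is odd and unramified in $E$, the numbers $\delta$ and $\ell$ are units at $p$, and $\pi_p$ is unramified. By \cite{CS}, the spherical vector $v^0_p$ can then be normalized by $W_{v^0_p}(1)=1$, and $W_{v^0_p}(t(y))=0$ for non-integral $y$.

\begin{lem}\label{l-unr}
For good $p$, the vector $v_p^0$ has non-zero image in $\pi_p^\ell$.
\end{lem}

\begin{proof}
Relation \eqref{big} holds for $|x|>1$, and gives $T_pv^0_p(y)=W_{v^0_p}(t(y))-W_{v^0_p}(t(py))$. At $y=1/p$ this is $-1$.
\end{proof}

\section{Generic cusp forms of arbitrary level}\label{s-glob}

We apply Proposition \ref{p-sl2} to restrictions of a generic cusp form, and separate the resulting Eisenstein series by their Euler products.

We fix a generic $\pi$ and $\ell\in\QQ^\times$. Let $S$ be a finite set of primes outside which all primes are good. Let $v=v_S\otimes\bigotimes_{p\notin S}v^0_p\in\pi_f$, where $v_S$ need not be a pure tensor. We put $E_S=\prod_{p\in S}E_p$ and $T_S=\bigotimes_{p\in S}T_p$.

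\begin{prop}\label{p-glob}
If $\F_\ell(v_\infty\otimes v)$ vanishes on $M(\A)$ for all $v_\infty\in\pi_\infty$, then the function $T_Sv_S$ on $E_S^\times$ is zero.
\end{prop}

The proof takes the next two subsections.

\subsection{Mellin transforms}
Let $\X$ be the group of Hecke characters of $E$ that are trivial on $\RR_{>0}$. For $\ph=v_\infty\otimes v$, $\tau\in\X$ and $\re s$ large we use the integral of \cite{GPS},
\[ f_{\tau,s}(h)=\int_{\A_E^\times}W_\ph\bigl(t(y)h\bigr)\,\tau(y)\,|y|_E^{(s-1)/2}\,d^\times y\qquad(h\in H(\A)). \]
It converges absolutely, by the usual gauge estimates for Whittaker functions. If $v_\infty$ has a weight under $\SO(2)$, then $f_{\tau,s}\in I(\omega_\tau^{-1},-s)$, where $\omega_\tau$ is the restriction of $\tau$ to $\A^\times$. By uniqueness of Whittaker models it is a product $f_{\tau,s,\infty}\otimes f_{\tau,s,S}\otimes f^S_{\tau,s}$ of local integrals. Interchanging two integrations gives
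\begin{equation}\label{Mel}
J_Sf_{\tau,s,S}=\M(\tau,s):=\int_{E_S^\times}T_Sv_S(y)\,\tau(y)\,|y|_E^{(s-1)/2}\,d^\times y .
\end{equation}

Choose an integer $q$, with $S$ as its set of prime divisors, such that $v_S$ is fixed by all $g\equiv1\bmod q$. Let $\X_q\subset\X$ consist of the characters whose conductor divides $q$. If $u\equiv1\bmod q$ is a finite unit idele and $h\in\SL_2(\hat\ZZ)$, then $h^{-1}t(u)h$ fixes $v$. So the finite part of $f_{\tau,s}(h)$ does not change when multiplied by $\tau(u)$. Hence
\begin{equation}\label{cond}
f_{\tau,s}=0\quad\text{for }\tau\notin\X_q .
\end{equation}
In the same way, $\M(\tau,s)=0$ if $\tau\notin\X_q$ is unramified outside $S$.

\begin{lem}\label{l-arch}
For each $\tau$ there is a vector $v_\infty$ with a weight under $\SO(2)$ such that $f_{\tau,s,\infty}(1)$ is not identically zero in $s$.
\end{lem}

\begin{proof}
Fix $s$ with large real part, and $v_0\in\pi_\infty$ with $W_{v_0}(1)\neq0$. For the vector $\pi_\infty(n(b,0))v_0$ we have
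\[ f_{\tau,s,\infty}(1)=\int_{\CC^\times}\psi_\infty(\Tr by)\,W_{v_0}(t(y))\,\tau_\infty(y)\,|y|_E^{(s-1)/2}\,d^\times y . \]
This is the Fourier transform of a non-zero finite measure on $\CC$, so it is non-zero for some $b$. For that $b$, the restriction of $f_{\tau,s,\infty}$ to $\SO(2)$ has a non-zero Fourier coefficient. We take the corresponding weight component of the vector.
\end{proof}

Let $\gamma_p(s,\omega)$ and $\gamma_\infty(s,\omega)$ be Tate's local gamma factors. The first is a non-zero rational function of $p^{-s}$. For $\tau\in\X_q$ we put
\[ A_\tau(s)=\M(\tau,s)\prod_{p\in S}\gamma_p(s,\omega_\tau),\qquad
B_\tau(s)=\frac{f^S_{\tau,s}(1)}{L^S(s,\omega_\tau)} . \]
Let $\K\subset\X_q$ be the subgroup of characters that are trivial on all ideles $u$ with $u\bar u=1$. For $\kappa\in\K$ we have $\kappa(y)=\kappa(\bar y)$ and $\kappa_\infty=1$. In particular $\K$ is finite.

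\begin{lem}\label{l-rel}
Under the hypothesis of Proposition \ref{p-glob} we have, for $\tau\in\X_q$ and $\re s$ large,
\begin{equation}\label{rel}
\sum_{\kappa\in\K}A_{\tau\kappa}(s)\,B_{\tau\kappa}(s)=0 .
\end{equation}
\end{lem}

\begin{proof}
Take $v_\infty$ as in Lemma \ref{l-arch}. For $u\bar u=1$ the element $t(u)$ commutes with $H$, and $[\U(1)]$ is compact. So
\[ \Phi(h)=\int_{[\U(1)]}\ph\bigl(t(u)h\bigr)\,\tau(u)\,du \]
is a rapidly decreasing function on $[H]$ of the kind considered in Section \ref{s-sl2}. The element $t(u)$ is the product of $m(u)^{-1}$ and a central element. So the hypothesis, applied to the translates of $v_\infty$, shows that $\F_\ell\Phi$ vanishes on $H(\RR)$.

Since $\ph$ is cuspidal, $\F_0\ph(g)=\sum_{y\in E^\times}W_\ph(t(y)g)$. On the compact group of idele classes of absolute value one, consider the smooth function
\[ y\mapsto\int_0^\infty\F_0\ph\bigl(t(ya)h\bigr)\,a^{s-1}\,\frac{da}a . \]
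Its Fourier series is $c\sum_{\tau'\in\X}f_{\tau',s}(h)\,\overline{\tau'(y)}$, with $c>0$. We integrate this against $\tau$ over $[\U(1)]$ and use \eqref{cond}. This gives $\Phi_s=c'\sum_{\kappa\in\K}f_{\tau\kappa,s}$, with $c'>0$.

All these sections have the same factor at infinity. By Proposition \ref{p-sl2} and \eqref{FE},
\[ J_\infty f_{\tau,s,\infty}\cdot\sum_{\kappa\in\K}\M(\tau\kappa,s)\,\frac{f^S_{\tau\kappa,s}(1)}{L^S(1-s,\omega_{\tau\kappa}^{-1})}=0 . \]
By Lemma \ref{l-arch} and \eqref{Jinf}, the first factor is non-zero for $s$ outside a discrete set. We insert the functional equation
\[ \frac1{L^S(1-s,\omega^{-1})}=\frac{\gamma_\infty(s,\omega)\prod_{p\in S}\gamma_p(s,\omega)}{L^S(s,\omega)} , \]
and divide by $\gamma_\infty(s,\omega_{\tau\kappa})$, which does not depend on $\kappa$.
\end{proof}

\subsection{Separation of the terms}
The function $B_\tau$ is an Euler product,
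\[ B_\tau(s)=\prod_{p\notin S}b_{\tau,p}(p^{-s/2})=\sum_{(k,q)=1}\beta_\tau(k)\,k^{-s/2}, \]
in which each $b_{\tau,p}$ is a power series with constant term $1$.

\begin{lem}\label{l-eul}
Let $p=\pp\bar\pp\notin S$ be split, and let $\kappa\in\K$ with $\kappa(\pp)\ne1$. Then $b_{\tau\kappa,p}\ne b_{\tau,p}$ for all but finitely many $\tau\in\X_q$.
\end{lem}

\begin{proof}
We identify $G(\QQ_p)$ with $\GL_3(\QQ_p)$ by means of $\pp$. Let $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ be the Satake parameter of $\pi_p$. By Shintani's formula \cite{Sh}, for $a,b\ge0$ the spherical Whittaker function at $\diag(p^a,1,p^{-b})$ equals $p^{-a-b}$ times the Schur function $s_{(a,0,-b)}(\alpha)$. We have the identity
\[ \sum_{a,b\ge0}s_{(a,0,-b)}(\alpha)\,X_1^aX_2^b=\frac{1-X_1X_2}{\prod_i(1-\alpha_iX_1)(1-\alpha_i^{-1}X_2)} . \]
With $\tau_1=\tau(\pp)$ and $\tau_2=\tau(\bar\pp)$ we obtain
\[ b_{\tau,p}(X)=\frac{(1-\tau_1\tau_2X^2)\,(1-\tau_1\tau_2\,p^{-1}X^2)}
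{\prod_{i=1}^3(1-\alpha_i\tau_1p^{-1/2}X)\,(1-\alpha_i^{-1}\tau_2\,p^{-1/2}X)} . \]
Since $\kappa(\pp)=\kappa(\bar\pp)$, we have $b_{\tau\kappa,p}(X)=b_{\tau,p}(\kappa(\pp)X)$.

Suppose that this equals $b_{\tau,p}(X)$. The rational function has degree $-2$, so $\kappa(\pp)^2=1$, and hence $\kappa(\pp)=-1$. The numerator is even, so the denominator is even too. Therefore the six numbers $\alpha_i\tau_1$ and $\alpha_i^{-1}\tau_2$ fall into three pairs of opposite numbers. As three is odd, some pair contains one number of each kind. So $\tau_1/\tau_2=-(\alpha_i\alpha_j)^{-1}$ for some $i,j$.

It remains to see that only finitely many $\tau\in\X_q$ have a given ratio $\tau_1/\tau_2$. Choose $r\ge1$ such that $\pp^r=(\varpi)$ with $\varpi\equiv1\bmod q$. Then $(\tau_1/\tau_2)^r=\tau_\infty(\bar\varpi/\varpi)$. Since $\bar\varpi/\varpi$ is not a root of unity, this value determines $\tau_\infty$. Only finitely many elements of $\X_q$ have a given component at infinity.
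\end{proof}

\begin{proof}[Proof of Proposition \ref{p-glob}]
We use the familiar argument for the linear independence of multiplicative functions; compare \cite{KMP}.

The support of $T_Sv_S$ is bounded in $E_S$. So for $\re s$ large, $A_\tau(s)$ is an absolutely convergent series $\sum_ja_\tau(j)j^{-s/2}$, where $j$ runs over positive rational numbers that are composed of primes in $S$ and have bounded denominator. If $k$ is prime to $q$, the product $jk$ determines $j$ and $k$. By the uniqueness theorem for Dirichlet series, \eqref{rel} implies
\begin{equation}\label{relk}
\sum_{\kappa\in\K}A_{\tau\kappa}(s)\,\beta_{\tau\kappa}(k)=0\qquad\text{for all $k$ prime to $q$.}
\end{equation}

For each $\kappa\ne1$ in $\K$ choose a split prime $p_\kappa\notin S$ at which $\kappa$ is non-trivial, with different primes for different $\kappa$. By Lemma \ref{l-eul}, all but finitely many $\tau\in\X_q$ satisfy $b_{\tau\kappa,p_\kappa}\neq b_{\tau,p_\kappa}$ for every $\kappa\ne1$. Fix such a $\tau$.

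Both series have constant term $1$. So there is a linear form $c_\kappa$, involving two coefficients of a power series, that takes the value $0$ on $b_{\tau\kappa,p_\kappa}$ and the value $1$ on $b_{\tau,p_\kappa}$. We apply the tensor product of these forms to the relations \eqref{relk} with $k=\prod_\kappa p_\kappa^{d_\kappa}$. Since each $\beta_{\tau\kappa}$ is multiplicative, only the term with $\kappa=1$ remains. Hence $A_\tau=0$, and $\M(\tau,s)=0$.

We conclude that $\M(\tau,s)=0$ for all but finitely many $\tau\in\X$ that are unramified outside $S$. To remove the exceptions, take an everywhere unramified $\lambda\in\X$ with $\lambda_\infty\ne1$. The unramified unitary characters of $E_S^\times$ form a compact group, so $\lambda^n\to1$ on $E_S^\times$ along some sequence $n\to\infty$. The characters $\tau\lambda^n$ are distinct, and dominated convergence in \eqref{Mel} gives $\M(\tau,s)=0$.

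So for large $\sigma$, the Fourier transform of the integrable function $T_Sv_S\,|\cdot|_E^\sigma$ vanishes at the restrictions of all unitary Hecke characters that are unramified outside $S$. The homomorphism
\[ E_S^\times\longrightarrow\A_E^\times\Big/E^\times\prod_{p\notin S}\mathcal O_p^\times \]
is injective, as one sees from the component at infinity. By Pontryagin duality these restrictions are dense in the dual of $E_S^\times$. Hence $T_Sv_S=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
Assume i). The $G(\RR)$-translates of $v_\infty$ span a dense subspace of $\pi_\infty$. So $\F_\ell(v'_\infty\otimes v)$ vanishes on $R(\A)$ for all $v'_\infty\in\pi_\infty$. Choose $S$ such that $v$ has the form used above. Proposition \ref{p-glob} applies to $\pi_f(n)v$ for each $n\in N(\QQ_S)$, and gives $T_S(\pi_S(n)v_S)=0$.

By Proposition \ref{p-loc}, the linear forms $u\mapsto T_p(\pi_p(n)u)(y)$ separate the points of $\pi_p^\ell$. Their tensor products therefore separate the points of $\bigotimes_{p\in S}\pi_p^\ell$. So $v_S$ has image zero in this space. This gives iii), with $L=L_S\times\prod_{p\notin S}\ZZ_p$ and $L_S$ large.

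Assume iii). We may enlarge $L$ to a group $q^{-1}\hat\ZZ$. Elements $g\in R(\A)G(\RR)$ commute with $Z(\A_f)$. Applying $\F_{\ell'}$ to the relation in iii) gives
\[ \F_{\ell'}\ph(g)\int_L\psi\bigl((\ell'-\ell)x\bigr)\,dx=0 . \]
For $\ell'\in\ell+q\ZZ$ the integral is $\vol(L)$, and ii) follows. Clearly ii) implies i).
\end{proof}

\section{Central values}\label{s-cv}

We expand $\F_\ell\ph$ in theta functions, and use Theorem \ref{thB} to show that infinitely many terms with prescribed ramification are non-zero.

\subsection{Fourier--Jacobi periods}
Fix a Hecke character $\mu$ of $E$ that restricts to $\eta$ on $\A^\times$. For $\ell\in\QQ^\times$ let $\Omega_\ell=\bigotimes\Omega_{\ell,p}$ be the Weil representation of $R(\A)$ in which $z(x)$ acts by $\psi(\ell x)$. The splitting over $M$ is determined by $\mu$, with the conventions of \cite{GGP}. A vector $\phi\in\Omega_\ell$ gives a theta function $\vartheta_\phi$ on $[R]$. For a character $\chi$ of $[M]$ we put
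\[ \mathcal P_\chi(\ph,\phi)=\int_{[R]}\ph(r)\,\overline{\vartheta_\phi(r)\chi(r)}\,dr,
\qquad \chi_E(y)=\chi\bigl(m(y/\bar y)\bigr). \]
The component $\chi_\infty$ plays the role of the metaplectic parameter $d$ in \cite{BM1}.

The theta functions span a dense subspace of the part of $L^2([N])$ with central character $\psi(\ell\,\cdot)$, and $[M]$ is compact and abelian. Hence
\begin{equation}\label{span}
\mathcal P_\chi(\ph,\phi)=0\text{ for all $\chi$ and $\phi$}\quad\Longrightarrow\quad\F_\ell\ph=0\text{ on }R(\A).
\end{equation}

We use three known results.
\begin{enumerate}
\item[a)] For $\Pi$ as in Theorem \ref{thC} there is a generic cuspidal $\pi$ whose standard base change is $\Pi\otimes\mu$ at all places. See \cite{Ro}, \cite{GJR} and \cite{GRS}.
\item[b)] If $\mathcal P_\chi$ is non-zero on this $\pi$, then $L(\frac12,\Pi\otimes\chi_E^{-1})\ne0$. This is one direction of the global Gan--Gross--Prasad conjecture for $\U(3)\times\U(1)$. See \cite{GiJR}, and \cite{BLX} for the general case.
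\item[c)] Let $p$ be non-split. The two pure inner forms of the pair $\U(3)\times\U(1)$ correspond to the two classes of $\ell$ modulo norms. The Vogan packet of $\pi_p$ has exactly one member $\pi'$ with $\Hom_R(\pi',\Omega_{\ell,p})\neq0$, for $\ell$ in the corresponding class. Its character on the component group is $\sigma\mapsto\varepsilon(\frac12,\sigma,\psi')$, with $\sigma$ as in $(\ast)$ and a specific non-trivial character $\psi'$ of $E_p/\QQ_p$. See \cite[Corollary 1.4 and \S3]{GI}.
\end{enumerate}

\subsection{Prescribed ramification}
Let $M_p^0$ be the maximal compact subgroup of $M(\QQ_p)$. For non-split $p$ it is the whole group. By the Stone--von Neumann theorem,
\[ \pi_p^\ell\cong\Omega_{\ell,p}\otimes V_p ,\]
where $V_p=(\pi_p\otimes\overline{\Omega_{\ell,p}})_{N(\QQ_p)}$ is a smooth representation of $M(\QQ_p)$. If the data at all other places are fixed, then $\mathcal P_\chi$ induces a linear form on $V_p$ that transforms according to $\chi_p$.

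\begin{lem}\label{l-V}
\begin{enumerate}
\item[i)] If $p$ is good and $\mu_p$ is unramified, then the image of $v_p^0$ has the form $\phi_p\otimes e_p$, where $e_p\ne0$ is fixed by $M_p^0$.
\item[ii)] If $p$ is split, then $V_p$ contains the regular representation $C_c^\infty(M(\QQ_p))$.
\end{enumerate}
\end{lem}

\begin{proof}
The $N(\ZZ_p)$-fixed vectors in $\Omega_{\ell,p}$ form a line, on which $M_p^0$ acts trivially. With Lemma \ref{l-unr} this gives i).

For ii), let $U\subset N$ be the abelian subgroup with matrix entries $x_{13}$ and $x_{23}$. Then $\Omega_{\ell,p}$ is compactly induced from a character of $UM$ that restricts to $\psi(\ell x_{13})$ on $U$. So, up to a twist, $V_p$ is the twisted Jacquet module of $\pi_p$ for this character of $U$. After conjugation this is the representation $\Phi^-(\pi_p)$ of the mirabolic subgroup of $\GL_2$, with $M$ acting as its diagonal torus. Since $\pi_p$ is generic, it contains the Kirillov space $C_c^\infty(\QQ_p^\times)$; see \cite[\S3]{BZ}. A twist does not change the isomorphism class of the regular representation.
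\end{proof}

\begin{prop}\label{p-inf}
Let $\pi$ be generic. Suppose that for each non-split $p$ there is $\ell_p\in\QQ_p^\times$ with $\Hom_R(\pi_p,\Omega_{\ell_p,p})\neq0$. Then for some $\ell\in\QQ^\times$ there are infinitely many $\chi$, trivial on $\prod_pM_p^0$, for which $\mathcal P_\chi$ is non-zero on $\pi$.
\end{prop}

\begin{proof}
Conjugation by $t(y)$ shows that the hypothesis depends only on the class of $\ell_p$ modulo norms. By i) in Lemma \ref{l-V} we may take $\ell_p=1$ for almost all $p$. Since $E$ is imaginary, $\A^\times$ is the product of $\QQ^\times$, $\RR^\times$ and the group of norms. So some $\ell\in\QQ^\times$ lies in the class of $\ell_p$ for all non-split $p$.

Suppose that for this $\ell$ there are only finitely many such characters, say $\chi_1,\dots,\chi_r$ with $r\ge0$. Let $S$ be a finite set that contains a split prime $p_0$, the primes that are not good, and the primes where $\mu$ ramifies. For each $p\in S$ choose a non-zero $M_p^0$-fixed vector $e_p\in V_p$. This is possible by the hypothesis if $p$ is non-split. For split $p$ we take $e_p\in C_c^\infty(M(\QQ_p))$.

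Let $m_0$ generate $M(\QQ_{p_0})/M_{p_0}^0\cong\ZZ$, and replace $e_{p_0}$ by
\[ \prod_{i=1}^r\bigl(m_0-\chi_i(m_0)\bigr)\,e_{p_0} . \]
This vector is still non-zero, since the group ring of $\ZZ$ has no zero divisors. For $p\in S$ choose $v_p\in\pi_p$ with image $\phi_p\otimes e_p\neq0$ in $\pi_p^\ell$. For $p\notin S$ take $v_p=v_p^0$. Put $v=\bigotimes v_p$.

Then $\mathcal P_\chi(v_\infty\otimes v,\phi)=0$ for all $v_\infty$, $\phi$ and $\chi$. Indeed, if $\chi$ is non-trivial on some $M_p^0$, this follows from the invariance of $e_p$. If $\chi$ is one of the $\chi_i$, it follows from the choice of $e_{p_0}$. For the remaining $\chi$ the period vanishes on all of $\pi$.

By \eqref{span}, statement i) in Theorem \ref{thB} holds for $v$. Statement iii) fails, because each $v_p$ has non-zero image in $\pi_p^\ell$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
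Take $\pi$ as in a). Suppose first that it satisfies the hypothesis of Proposition \ref{p-inf}. The map $\chi\mapsto\chi_E$ is injective, by Hilbert's Theorem 90. If $\chi$ is trivial on $\prod_pM_p^0$, then $\lambda=\chi_E^{-1}$ is anticyclotomic and unramified at all primes. So b) gives the conclusion of part i).

We check the hypothesis under condition $(\ast)$. If the parameter of $\pi_p$ is not tempered, then $\pi_p$ is the only member of its packet on either pure inner form, and c) applies. If it is tempered, then $(\ast)$ says that the character in c) is trivial or equal to $\sigma\mapsto(-1)^{\dim\sigma}$. These two characters belong to the unique generic member of the packet on the two pure inner forms; see \cite[\S2.4]{GI}. That member is $\pi_p$. This proves i).

For ii), note that the hypothesis holds at almost all non-split $p$, by i) in Lemma \ref{l-V}. Let $p$ be one of the others. The group $Z(\QQ_p)$ acts non-trivially in the generic representation $\pi_p$, so $\pi_p^{\ell_p}\ne0$ for some $\ell_p\in\QQ_p^\times$. The compact group $M(\QQ_p)$ then has an eigenvector in $V_p$, with some character $\chi_p$.

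The product of the groups $M(\QQ_p)$ over all non-split primes embeds in $[M]$ as a closed subgroup. So there is a character $\chi_0$ of $[M]$ that equals $\chi_p$ at the exceptional primes and is trivial at the other non-split primes. The generic representation $\pi\otimes(\chi_0^{-1}\circ m\circ\det)$ satisfies the hypothesis of Proposition \ref{p-inf}. Its base change is $\Pi\otimes\lambda_0\otimes\mu$, with $\lambda_0=\chi_{0,E}^{-1}$. The first paragraph now gives ii).
\end{proof}

\end{document}
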